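\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=0.8cm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
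\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\Autr}{\Aut_{\mathrm{red}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Extremal metrics on fibre bundles over curves]{Extremal K\"ahler metrics on holomorphic fibre bundles over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify extremal K\"ahler metrics on holomorphic fibre bundles with reductive structure group over a curve of positive genus. The fibre is any compact K\"ahler manifold, and the K\"ahler class is not assumed to be adiabatic. An extremal metric in any class forces the principal bundle to admit a Yang--Mills connection. In the classes induced from the fibre and the base, which are all classes if the fibre has $b_1=0$, the metric is assembled from this connection and a weighted extremal metric on the fibre. The proof rests on a structure theorem for every fibration of an extremal manifold over such a curve, singular fibres included: the vertical Hamiltonian vector fields commuting with the extremal field form the direct sum of a flat bundle of local Killing fields and a negative bundle. We also obtain an Atiyah--Bott formula for the infimum of the Calabi functional.
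\end{abstract}

\maketitle

\section{Introduction}

A holomorphic fibre bundle supports two kinds of canonical structure: Yang--Mills connections on its principal bundle, and extremal K\"ahler metrics, such as those of constant scalar curvature (cscK), on its total space. The two are known to be linked in \emph{adiabatic} K\"ahler classes, where the fibres are very small. Following Hong \cite{Hong}, Fine \cite{Fine} and Br\"onnle \cite{Bro}, Dervan and Sektnan \cite{DS} built extremal metrics in such classes out of optimal symplectic connections. McCarthy \cite{McC} showed that, on a fibre bundle with cscK fibre and no vertical automorphisms, these amount to Hermite--Einstein connections. The constructions are perturbative, and do not decide what happens in a given K\"ahler class.

Over a curve, the answer in every class is known in special cases. For ruled surfaces it goes back to \cite{BdB,Fuj92,LeB,AT}. In higher rank, following Ross and Thomas \cite{RT}, Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT} proved that $\PP(E)$ is cscK exactly when $E$ is polystable. They conjectured that an extremal metric exists exactly when $E$ is a sum of stable bundles, and that it is always given by a generalised Calabi ansatz. These questions were answered by Apostolov and Keller \cite{AK} and by Jubert and Yin \cite{JY}. Isopoussu \cite{Iso} obtained partial results for flag bundles. Apostolov, Jubert and Lahdili \cite{AJL} treated arbitrary fibres when the structure group is a torus, in which case no stability condition on the bundle appears.

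In this article we treat an arbitrary fibre and a reductive structure group. Throughout, $C$ is a compact Riemann surface of genus $g\geq1$, and $\omega_C$ is its metric of area $2\pi$ and constant scalar curvature $s=4(1-g)$. (In genus zero the structure group always reduces to a torus.) Let $Y$ be a compact K\"ahler manifold of dimension $m$, let $K$ be a maximal compact subgroup of its reduced automorphism group $H=\Autr(Y)$, and let $G=K^\CC$. For a holomorphic principal $G$-bundle $P\to C$ we put
$$\pi:X=P\times_GY\longrightarrow C.$$
Every reductive subgroup of $H$ is conjugate into $G$, and $G=H$ if $Y$ admits a cscK metric.

A unitary connection $A$ on $P$ and an invariant metric $\omega_Y$ in a K\"ahler class $\alpha$, with mean zero moment map $\mu$, define a coupling form $\omega_A$ on $X$. We write $\alpha_P$ for its class. If $b_1(Y)=0$, every K\"ahler class on $X$ has the form $\alpha_P+c[\omega_C]$. The Harder--Narasimhan type of $P$ is a conjugacy class of elements $\tau\in\fk$. Let $K_\tau\subset K$ be the centraliser of $\tau$ and put $\mu_\tau=\langle\mu,\tau\rangle$. We call a $K_\tau$-invariant K\"ahler metric $\omega_Y$ \emph{$(\tau,c)$-extremal} if $v=c+\mu_\tau$ is positive and
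\begin{equation}\label{eq:h}
h=S(\omega_Y)+\frac{s+2\Delta v}{v}
\end{equation}
is a Killing potential on $Y$. This is an instance of Lahdili's weighted scalar curvature equation \cite{Lah}. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $X=P\times_GY$, where $P$ has type $\tau$.
\begin{enumerate}
\item If $X$ admits an extremal metric in any K\"ahler class, then $P$ admits a Yang--Mills connection.
\item The class $\alpha_P+c[\omega_C]$ contains an extremal metric if and only if $P$ admits a Yang--Mills connection $A$ and $\alpha$ contains a $(\tau,c)$-extremal metric $\omega_Y$. In that case every extremal metric in the class equals $\omega_A+c\,\omega_C$, up to an automorphism of $X$.
\end{enumerate}
\end{theorem}

No canonical metric on $Y$ is assumed here. When there is one, we obtain Hitchin--Kobayashi correspondences for the total space itself.

\begin{corollary}\label{cor:HK}
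Let $X=P\times_GY$.
\begin{enumerate}
\item If $Y$ admits an extremal metric, then $X$ admits an extremal metric if and only if $P$ admits a Yang--Mills connection.
\item If $\alpha$ contains a cscK metric and $c>0$, then $\alpha_P+c[\omega_C]$ contains a cscK metric if and only if $P$ is polystable of degree zero. The metric is then locally a product.
\end{enumerate}
\end{corollary}

Thus, over a curve, the condition which \cite{McC} extracts from the adiabatic limit governs the total space at every scale. For $Y=\PP^m$ we recover the existence criteria of \cite{ACGT,AK}, without computing a Donaldson--Futaki invariant.

Bundles with no Yang--Mills connection can also be understood. Atiyah and Bott \cite{AB} showed that the infimum of the Yang--Mills functional depends only on the type, and this was Donaldson's model for his conjecture on the Calabi functional \cite{Don}. The next theorem connects the two. Here $\bar S$ is the average scalar curvature of the class.

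\begin{theorem}\label{thm:AB}
Suppose that $\alpha$ contains a $(\tau,c)$-extremal metric $\omega_Y$. Then for every $P$ of type $\tau$ the class $\Omega=\alpha_P+c[\omega_C]$ is K\"ahler, and
$$\inf_{\omega\in\Omega}\int_X(S(\omega)-\bar S)^2\frac{\omega^{m+1}}{(m+1)!}=2\pi\int_Y(h-\bar S)^2\,v\,\frac{\omega_Y^m}{m!}.$$
The infimum is attained if and only if $P$ admits a Yang--Mills connection.
\end{theorem}

Both theorems come from a result which requires neither isotriviality, smoothness nor reductivity. For any fibration of a compact K\"ahler manifold over $C$, the vertical holomorphic vector fields with a holomorphy potential form a vector bundle $\cH$ on $C$. If the metric is extremal, then $\cH=\bigoplus_{\lambda\in\RR}\cH_\lambda$ splits into eigenbundles for the bracket with $\nabla^{1,0}S$. We call a vector bundle \emph{negative} if all its non-zero subsheaves have negative degree.

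\begin{theorem}\label{thm:split}
Let $(X,\omega)$ be a compact extremal K\"ahler manifold, and $\pi:X\to C$ any surjective holomorphic map with connected fibres. Then $\cH_\lambda$ is negative for $\lambda<0$, and
$$\cH_0=(\cK\otimes_\RR\cO_C)\oplus\cN,$$
where $\cN$ is negative and $\cK$ is an orthogonal local system on $C$ whose local sections are Killing fields of $\omega$.
\end{theorem}

For a cscK metric we have $\cH=\cH_0$, so a subbundle of $\cH$ of positive degree obstructs cscK metrics, even if it has no sections. The statement has the shape of Fujita's decomposition of $\pi_*K_{X/C}$ into a flat and an ample part \cite{Fujita}. In the non-isotrivial setting of \cite{DS} it gives the following.

\begin{corollary}\label{cor:noniso}
Let $\pi:X\to C$ be a holomorphic submersion with connected fibres such that the groups $\Autr(X_b)$ are reductive and of constant dimension. If $X$ is compact and admits a cscK metric $\omega$, in any class, then $\cH$ is polystable of degree zero, and each $\omega|_{X_b}$ is invariant under a maximal compact subgroup of $\Autr(X_b)$.
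\end{corollary}

The proof of Theorem \ref{thm:split} starts from the integration by parts of Lichnerowicz and Calabi \cite{Cal85}, which remains valid for potentials with values in a flat unitary bundle. A stable bundle of positive slope on $C$ is a quotient of a flat unitary bundle of infinite rank, given by the classical reproducing kernels of the plane and the disc, as in \cite{Cal53}. So the integration by parts detects subbundles of $\cH$, and not only its sections. The splitting then comes from the bilinear form of Futaki and Mabuchi \cite{FM}.

\subsection{Outlook}

The hypotheses of Theorem \ref{thm:main} cannot simply be removed. Over bases of higher dimension, $\PP(E)$ can be cscK although $E$ has no Hermite--Einstein metric \cite{OS}. When $b_1(Y)>0$, classes not of the form $\alpha_P+c[\omega_C]$ can fail to contain cscK metrics even on a product of curves \cite{Ross}. Finally, let $E$ be stable of rank at least four and $g\geq2$. The blow-up of $\PP(E)$ along a section is a fibre bundle with non-reductive structure group. It is cscK by \cite{SS} and has no holomorphic vector fields, yet its fibre has no cscK metric. For such bundles, and for singular fibrations, Theorem \ref{thm:split} gives necessary conditions only, and it would be interesting to find sufficient ones.

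\section{Preliminaries}

\subsection{Extremal K\"ahler metrics}

All manifolds are connected. Let $(Z,\omega)$ be compact K\"ahler, with Riemannian scalar curvature $S$ and Laplacian $\Delta=d^*d$. For a complex function $f$ define $\nabla^{1,0}f$ by $\iota_{\nabla^{1,0}f}\,\omega=i\dbar f$, and put $\cD f=\dbar\nabla^{1,0}f$. If $\cD f=0$ then $f$ is a \emph{holomorphy potential}, and we associate to it the real vector field with $(1,0)$-part $i\nabla^{1,0}f$. If $f$ is also real, it is a \emph{Killing potential}. The associated field $J\nabla f$ is then Killing, and $\iota_{J\nabla f}\,\omega=-df$.

The fields with a holomorphy potential form the Lie algebra of a connected linear algebraic group $\Autr(Z)$, independent of $\omega$ \cite{Fuj78,LS}. For any maximal compact subgroup $K'$ we therefore have $\Autr(Z)=(K')^\CC\ltimes U$ with $U$ unipotent. The centraliser of a torus $T\subset K'$ is
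\begin{equation}\label{eq:cent}
Z_{K'}(T)^\CC\ltimes U^T,
\end{equation}
which is connected and has $Z_{K'}(T)$ as a maximal compact subgroup.

Put $\chi=\nabla^{1,0}S$, $\cL=2\cD^*\cD$ and $\bar\cL f=\overline{\cL\bar f}$. The standard formula for the Lichnerowicz operator \cite[\S4.1]{Sze} gives the local identity
\begin{equation}\label{eq:lich}
\bar\cL f-\cL f=(\chi-\bar\chi)f .
\end{equation}
The metric is \emph{extremal} if $\chi$ is holomorphic.

\begin{theorem}\label{thm:classical}
Let $Z$ be a compact K\"ahler manifold.
\begin{enumerate}
\item \textup{(\cite{Cal85})} The isometries of an extremal metric in $\Autr(Z)$ form a maximal compact subgroup.
\item \textup{(\cite{BB})} Two cohomologous extremal metrics differ by an automorphism.
\item \textup{(\cite{Chen,BB})} Let $\cM$ be the Mabuchi functional, with $d\cM(\dot\varphi)=-\langle\dot\varphi,S-\bar S\rangle_{L^2}$, and $d$ the $L^2$ path distance on K\"ahler potentials. Then
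$\cM(\psi)-\cM(\varphi)\geq-d(\varphi,\psi)\,\|S(\omega_\varphi)-\bar S\|_{L^2}.$
\end{enumerate}
\end{theorem}

\subsection{Yang--Mills principal bundles}

By the Narasimhan--Seshadri theorem \cite{NS}, a stable vector bundle on $C$ of slope $\sigma$ has a Hermitian metric with curvature $iF=\sigma\,\omega_C\otimes\mathrm{id}$.

A \emph{unitary connection} on $P$ is the Chern connection $A$ of a smooth reduction to $K$. It is \emph{Yang--Mills} if $\Lambda_{\omega_C}F_A$ is parallel. In that case $A$ reduces to a $K_\tau$-bundle on which $F_A=\tau\,\omega_C$, for some $\tau\in\fk$. Refining the Harder--Narasimhan reduction by a Jordan--H\"older reduction gives the following.

\begin{theorem}[{\cite[\S10]{AB}, \cite{Ram75,Ram96}}]\label{thm:HN}
Every $P$ has a holomorphic reduction $P_R$ to a parabolic subgroup $R=M\ltimes N$ of $G$, with Levi factor $M=K_M^\CC$ and $K_M\subset K$, such that:
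\begin{enumerate}
\item $P_M=P_R/N$ has a unitary connection with curvature $\tau\,\omega_C$, where $\tau$ lies in the centre $\fz(\fk_M)$;
\item for each weight space $\fn_\gamma\subset\fn$ of $\fz(\fk_M)$, the bundle $P_M\times_M\fn_\gamma$ has non-negative degree.
\end{enumerate}
The conjugacy class of $\tau$ depends only on $P$, and contains the values of $\Lambda_{\omega_C}F_A$ for any Yang--Mills connection $A$ on $P$.
\end{theorem}

This conjugacy class is the \emph{type} of $P$. The bundle has a flat unitary connection exactly when it is polystable of degree zero \cite{Ram75}, where degree zero refers to the line bundles given by the characters of $G$.

\subsection{Coupling forms}

Let $K'\subset K$ be a closed subgroup and $Q$ a principal $K'$-bundle with a connection $A$ whose curvature has type $(1,1)$. Let $\omega_Y\in\alpha$ be $K'$-invariant with mean zero moment map $\mu$. The form
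$$\omega_A=\omega_Y+d\langle\mu,A\rangle$$
descends from $Q\times Y$ to a closed $(1,1)$-form on $Q\times_{K'}Y$. It has vertical part $\omega_Y$, horizontal part $\langle\mu,F_A\rangle$ and no mixed part; see \cite{GLS} and \cite[Prop.~3.3]{McC}. Its class $\alpha_P$ depends only on $\alpha$ and $P=Q\times_{K'}G$. The range of each component of $\mu$ is independent of $\omega_Y\in\alpha$.

We will use the following case of the theorem of Apostolov, Jubert and Lahdili on semisimple principal fibrations.

\begin{theorem}[\cite{AJL}]\label{thm:AJL}
Let $\mathbb T\subset K$ be a maximal torus. Let $Q$ be a principal $\mathbb T$-bundle over a compact curve with a constant curvature metric $\omega_{C'}$, and $A$ a connection on $Q$ with curvature $\tau\,\omega_{C'}$. Suppose that $c+\mu_\tau>0$. If $[\omega_A+c\,\omega_{C'}]$ contains an extremal metric, then $\omega_A+c\,\omega_{C'}$ is itself extremal for some $\mathbb T$-invariant $\omega_Y\in\alpha$.
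\end{theorem}

\section{Fibrations over curves}

In this section $(X,\omega)$ is any compact K\"ahler manifold of dimension $m+1$, and $\pi:X\to C$ is a surjective holomorphic map with connected fibres.

\subsection{The bundle of holomorphy potentials}

\begin{definition}
For an open set $B\subset C$, let $\cH(B)$ be the space of smooth complex functions $f$ on $\pi^{-1}(B)$ such that $\cD f=0$ and $\int_{X_b}f\omega^m=0$ for every regular value $b\in B$. This is an $\cO_C$-module under multiplication.
\end{definition}

\begin{lemma}\label{lem:H}
The map $f\mapsto\nabla^{1,0}f$ identifies $\cH$ with the kernel of
$$\pi_*(\ker d\pi)\to R^1\pi_*\cO_X,\qquad V\mapsto[\iota_V\omega].$$
In particular $\cH$ is a holomorphic vector bundle. The formula
$$\beta(f,f')(b)=\int_{X_b}ff'\,\omega^m$$
defines a holomorphic symmetric bilinear form on $\cH$.
\end{lemma}

\begin{proof}
Suppose $V=\nabla^{1,0}f$ is holomorphic on $\pi^{-1}(B)$. The fibres are compact and connected, so $V$ projects to a vector field $V_C$ on $B$. Over the regular values,
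$$i(m+1)\,\dbar\,\pi_*(f\omega^m)=\pi_*(\iota_V\omega^{m+1})=\iota_{V_C}\pi_*\omega^{m+1},$$
and $\pi_*\omega^{m+1}$ is positive. So $V$ is vertical exactly when $\pi_*(f\omega^m)$ is holomorphic there. In particular sections of $\cH$ give vertical fields, which lie in the stated kernel.

Conversely, a section $V$ of the kernel has a potential $f$ locally over $C$. The fibre average of $f$ is holomorphic over the regular values and locally bounded, so it extends holomorphically. Subtracting it gives a potential in $\cH$. This potential is unique, since a holomorphic function is constant on the fibres. So $\cH$ is the kernel, which is coherent and torsion-free, hence locally free.

For $f,f'\in\cH(B)$ with vertical fields $V,V'$ we have
$$i(m+1)\,\dbar\beta(f,f')=\pi_*\big(\iota_{fV'+f'V}\,\omega^{m+1}\big)=0$$
over the regular values. Being locally bounded, $\beta(f,f')$ extends holomorphically over $B$.
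\end{proof}

On each smooth fibre, $\beta$ is the Futaki--Mabuchi form.

\begin{lemma}\label{lem:const}
Let $B$ be connected, and suppose that $f$ and $\bar f$ both lie in $\cH(B)$. Then $\beta(f,\bar f)$ is constant. If $f\neq0$ this constant is positive, and $f$ is a nowhere vanishing section of $\cH$.
\end{lemma}

\begin{proof}
The function $\beta(f,\bar f)=\int_{X_b}|f|^2\omega^m$ is holomorphic and real, hence constant. It vanishes only if $f=0$, and by bilinearity it vanishes at any zero of the section $f$.
\end{proof}

\subsection{Twisted holomorphy potentials}

Suppose from now on that $\omega$ is extremal. A global field with a holomorphy potential has a zero. So does its projection to $C$, which must then vanish because $g\geq1$. In particular $\chi$ is vertical.

The closure $T$ of the flow of $J\nabla S=i(\chi-\bar\chi)$ is a compact torus of holomorphic isometries preserving each fibre. It acts $\cO_C$-linearly on $\cH$, and so
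$$\cH=\bigoplus_{\lambda\in\RR}\cH_\lambda,\qquad\cH_\lambda=\{f:(\chi-\bar\chi)f=\lambda f\}.$$
In terms of $V=\nabla^{1,0}f$, the condition is $[\chi,V]=\lambda V$. The following is the key step.

\begin{proposition}\label{prop:key}
Let $W$ be a Hermitian holomorphic vector bundle on $C$ with $iF_W=\sigma\,\omega_C\otimes\mathrm{id}$ and $\sigma\geq0$. Let $\phi:W\to\cH_\lambda$ be a non-zero holomorphic map. Then $\lambda\geq0$. If $\lambda=0$, then $\sigma=0$, and $\overline{\phi(e)}$ is a section of $\cH_0$ for every parallel local section $e$ of $W$.
\end{proposition}

\begin{proof}
Let $\Gamma=\pi_1(C)$ act on the universal cover $\tilde C$, which is the plane or the unit disc with coordinate $z$. Let $\tilde X=X\times_C\tilde C$. For $\nu\geq0$ put
$$k(z,w)=e^{\nu z\bar w}\quad(g=1),\qquad k(z,w)=(1-z\bar w)^{-\nu}\quad(g\geq2).$$
In both cases
$$k(z,w)=\sum_{n\geq0}c_nz^n\bar w^n,\qquad c_0=1,\quad c_1=\nu,\quad c_n\geq0,$$
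and $\ddb\log k(z,z)$ is $\nu$ times a fixed positive multiple of $\omega_C$. Choose $\nu$ so that this form is $\sigma\omega_C$. Multiplying the metric of $W$ by $k(z,z)$ makes it flat over $\tilde C$. So there is a holomorphic frame $e_1,\dots,e_r$ over $\tilde C$ with $\langle e_a,e_b\rangle=\delta_{ab}/k(z,z)$.

Consider the section
$$k(z,w)\sum_ae_a(z)\otimes\overline{e_a(w)}$$
of $W\boxtimes\overline W$ over $\tilde C\times\tilde C$. It is holomorphic in $z$ and antiholomorphic in $w$, so it is determined by its restriction to the diagonal. That restriction is the dual metric of $W$, which is $\Gamma$-invariant. Hence the section is invariant under the diagonal action of $\Gamma$.

Now define functions on $\tilde X$ by
$$f_{a,n}=\sqrt{c_n}\,z^n\phi(e_a).$$
Each is a section of $\cH_\lambda$ over $\tilde C$. By the previous paragraph, the function
$$\mathsf K(x,y)=\sum_{a,n}f_{a,n}(x)\overline{f_{a,n}(y)}$$
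on $\tilde X\times\tilde X$ is $\Gamma$-invariant. The series converges locally uniformly, together with all its derivatives.

For any smooth function $u$ we have
$$\bar u\,\bar\cL u=2|\cD\bar u|^2+\operatorname{div}\Xi(u),$$
where the vector field $\Xi(u)$ is a sum of metric contractions of covariant derivatives of $u$ with covariant derivatives of $\bar u$. Take $u=f_{a,n}$. Then $\cL u=0$, so $\bar\cL u=\lambda u$ by \eqref{eq:lich}. Summing gives
$$\lambda\sum|f_{a,n}|^2=2\sum|\cD\bar f_{a,n}|^2+\operatorname{div}\sum\Xi(f_{a,n}).$$
Each of the three sums is obtained by differentiating $\mathsf K$ covariantly in $x$ and $y$, restricting to the diagonal, and contracting. Each is therefore $\Gamma$-invariant and descends to the compact manifold $X$. Integrating, we find
\begin{equation}\label{eq:key}
\lambda\int_X\sum_{a,n}|f_{a,n}|^2\,\omega^{m+1}=2\int_X\sum_{a,n}|\cD\bar f_{a,n}|^2\,\omega^{m+1}.
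\end{equation}
Since $\phi\neq0$, this shows $\lambda\geq0$.

If $\lambda=0$, then \eqref{eq:key} shows that every $\bar f_{a,n}$ is a holomorphy potential. It is $T$-invariant with zero fibre integrals, so it is a section of $\cH_0$. The section $f_{a,1}=\sqrt\nu\,z\,\phi(e_a)$ vanishes at $z=0$, and hence vanishes identically by Lemma \ref{lem:const}. Thus $\nu=0$, that is, $\sigma=0$. The $e_a$ are then parallel and $f_{a,0}=\phi(e_a)$, which proves the last assertion.
\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem \ref{thm:split}]
A bundle which is not negative contains a stable subsheaf of non-negative slope. So by the Narasimhan--Seshadri theorem and Proposition \ref{prop:key}, $\cH_\lambda$ is negative for $\lambda<0$.

Consider a $\CC$-linear map of sheaves from a unitary local system of finite rank to $\cH_0$. By the identity theorem its kernel is a local system, so its image is again a unitary local system. By Proposition \ref{prop:key}, the conjugate of any section of the image lies in $\cH_0$. By Lemma \ref{lem:const}, each stalk of the image therefore injects into the fibre of $\cH_0$. The ranks of these images are thus bounded. The sum of two such images is another, so there is a largest one, which we call $\cK^\CC$.

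The conjugate of $\cK^\CC$ is also a unitary local system in $\cH_0$, so it equals $\cK^\CC$. Hence $\cK^\CC$ is the complexification of a local system $\cK$ of Killing potentials. The form $\beta$ is locally constant and positive definite on $\cK$. It follows that $\cU=\cK\otimes_\RR\cO_C$ is a subbundle of $\cH_0$ on which $\beta$ is everywhere non-degenerate. If $\cN$ is its $\beta$-orthogonal complement, then $\cH_0=\cU\oplus\cN$ holomorphically.

Finally, let $W\subset\cN$ be a stable subsheaf of non-negative slope. By Proposition \ref{prop:key} the slope is zero, so $W$ is spanned by a unitary local system. Then $W\subset\cU$, which is absurd. So $\cN$ is negative.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:noniso}]
The holomorphy potentials of $X_b$ are the holomorphic sections over $X_b$ of the bundle $\CC\oplus\ker d\pi$ with Dolbeault operator $(f,V)\mapsto(\dbar f+i\,\iota_V\omega,\dbar V)$. Their dimension is constant, so by Grauert's theorem the fibre of $\cH$ at $b$ is the Lie algebra of $\Autr(X_b)$.

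The Futaki--Mabuchi form depends only on the K\"ahler class \cite{FM}. Computing it with a metric invariant under a maximal compact subgroup, and using reductivity, we see that it is non-degenerate. So $\cH\cong\cH^*$ has degree zero. As $\cH=\cH_0$, Theorem \ref{thm:split} forces $\cN=0$. Thus $\cH$ is flat and unitary, and the Killing fields $\cK_b$ span the Lie algebra of $\Autr(X_b)$ over $\CC$.
\end{proof}

\begin{example}
Let $X$ be the blow-up of $\PP(E)\to C$ along a submanifold contained in the fibres over $b_1,\dots,b_k$. Vertical fields vanishing on these fibres lift to $X$, so $\cH$ contains $\End_0(E)(-b_1-\dots-b_k)$. If the largest and smallest Harder--Narasimhan slopes of $E$ differ by more than $k$, this sheaf has a subsheaf of positive degree. Then no K\"ahler class on $X$ contains a cscK metric.
\end{example}

\section{Isotrivial fibrations}

We return to $X=P\times_GY$. Write $H=G\ltimes U$, with Lie algebra $\fh$, so that $\cH=P\times_G\fh$.

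\subsection{Induced extremal metrics}

The following computation is the usual one for the generalised Calabi ansatz \cite{ACGT,AJL}.

\begin{proposition}\label{prop:induced}
Let $A$ be a connection on a principal $K'$-bundle over $C$ with $F_A=\tau\,\omega_C$, where $K'\subset K_\tau$ is connected and contains a maximal torus of $K$. Let $\omega_Y$ be $K'$-invariant, with $v=c+\mu_\tau>0$. Then $\omega_A+c\,\omega_C$ is a K\"ahler metric with scalar curvature $h$, as in \eqref{eq:h}. It is extremal if and only if $h$ is a Killing potential on $Y$. In that case $h=\mu_\zeta+\mathrm{const}$ for some $\zeta\in\fz(\fk')$.
\end{proposition}

\begin{proof}
The form has vertical part $\omega_Y$ and horizontal part $v\omega_C$, so it is K\"ahler, with volume form $v\,\omega_Y^m\wedge\omega_C/m!$. Its Ricci form is therefore
$$\rho_A+\tfrac s2\,\omega_C-\ddb\log v,$$
where $\rho_A$ is the curvature of the relative anticanonical bundle. This is the coupling form of $\Ric\omega_Y$, whose moment map is $\frac12\Delta\mu$. So $\rho_A$ has vertical part $\Ric\omega_Y$ and horizontal part $\frac12(\Delta v)\omega_C$. Similarly, for an invariant function $u$ on $Y$, the horizontal part of $\ddb u$ is $\frac12\langle du,dv\rangle\omega_C$. Taking twice the trace, the scalar curvature is
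$$S(\omega_Y)+\Delta\log v+\frac1v\Big(\Delta v+s-\frac{|dv|^2}{v}\Big)=h .$$

The gradient of $h$ is vertical, and agrees on each fibre with its gradient on $Y$. So if the metric is extremal, $h$ is a Killing potential on $Y$. Conversely, suppose that it is. Its Killing field commutes with $K'$, which contains a maximal compact torus of $H$, so the field is some $\zeta\in\fz(\fk')$. Then $\zeta$ acts holomorphically on the total space with Hamiltonian $\mu_\zeta$, so the metric is extremal.
\end{proof}

Taking $K'=K_\tau$ proves the existence statement in Theorem \ref{thm:main}(ii). The description of all extremal metrics in the class then follows from Theorem \ref{thm:classical}(ii).

\subsection{Induced Yang--Mills connections}

We now recover the connection from the metric. The next result contains Theorem \ref{thm:main}(i).

\begin{proposition}\label{prop:YM}
Let $\omega$ be an extremal metric on $X$, in any class. After pulling $\omega$ back by an element of $\Autr(X)$, the following holds. There are a connected subgroup $K_L\subset K$, a holomorphic reduction $P_L$ of $P$ to $L=K_L^\CC$, and a reduction $Q$ of $P_L$ to $K_L$ with Chern connection $A$, such that:
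\begin{enumerate}
\item $F_A=\tau\,\omega_C$ with $\tau\in\fz(\fk_L)$;
\item every parallel local section of $\ad Q$ is a Killing field of $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Lie algebra of $\Autr(X)$ is $H^0(C,\cH)$, since the fields in it are vertical. So $\Autr(X)$ is the semidirect product of $\Aut_0(P)$ with the simply connected nilpotent group $\exp H^0(C,P\times_G\fu)$. Every compact subgroup is therefore conjugate into $\Aut_0(P)$, and we may assume that the torus $T$ generated by $J\nabla S$ lies in $\Aut_0(P)$.

Each $p\in P$ determines a homomorphism $\theta_p:T\to G$ by $t\cdot p=p\,\theta_p(t)$. By the rigidity of homomorphisms from a compact group, these are all conjugate to a single $\theta:T\to K$. Put $K_L=Z_K(\theta(T))$. Then $P_L=\{p:\theta_p=\theta\}$ is a holomorphic reduction to $L$, and $\ad P_L\subset\cH_0$.

Write $\cH_0=\cU\oplus\cN$ as in Theorem \ref{thm:split}, with $\cU=\cK\otimes_\RR\cO_C$. The kernel of the projection $\ad P_L\to\cN$ is a subsheaf of $\cU$, so it has degree at most zero. The image has negative degree unless it vanishes. Since $L$ is reductive, $\deg\ad P_L=0$, and we conclude that $\ad P_L\subset\cU$.

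On the other hand, $\cK_b$ consists of Killing fields of $X_b$ commuting with $T$. It thus lies in the Lie algebra of a compact subgroup of $Z_H(\theta(T))$. By \eqref{eq:cent},
$$\rk\cU\leq\dim K_L=\rk\ad P_L.$$
Hence $\cU=\ad P_L$, and each $\cK_b$ is the Lie algebra of a maximal compact subgroup of the automorphism group of the fibre $(P_L)_b$.

There is an $L$-equivariant splitting
$$L/K_L\;\cong\;L/K_LZ(L)\;\times\;L/K_L[L,L],$$
whose first factor parametrises the maximal compact subgroups of $L$. So a reduction of $P_L$ to $K_L$ amounts to a smooth family of maximal compact subgroups, together with a Hermitian structure on the torus bundle $P_L/[L,L]$. We take the family given by $\cK$, and a Hermitian structure of constant curvature. Let $Q$ be the resulting reduction and $A$ its Chern connection.

Two connections are now defined on $\ad P_L$: the one induced by $A$, and the flat one with parallel sections $\cK$. Both have $(0,1)$-part $\dbar$, and both preserve the real subbundle $\ad Q$. Their difference is real and of type $(1,0)$, so they coincide. This proves (ii), and shows that $F_A$ is central. The central part of $F_A$ is constant by construction, which proves (i).
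\end{proof}

\subsection{The metric on the fibre}

The local symmetries in Proposition \ref{prop:YM}(ii) allow us to move the metric to a different fibre bundle, whose structure group is a circle.

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\omega\in\alpha_P+c[\omega_C]$ be extremal, and let $Q$, $A$ and $\tau$ be as in Proposition \ref{prop:YM}. It remains to find a $(\tau,c)$-extremal metric in $\alpha$.

The characters of $L$ define line bundles of integer degree, and they restrict to a subgroup of finite index in the characters of the connected centre of $L$. So $\exp(2\pi\ell\tau)=1$ for some integer $\ell\geq1$. Since $g\geq1$, there is a connected \'etale cover $C'\to C$ of degree $\ell$. It carries a principal $\RR/2\pi\ell\ZZ$-bundle $Q'$ with a connection of curvature $\omega_C$. Let this circle act on $Y$ by $t\mapsto\exp(t\tau)$, and let $X'\to C'$ be the associated bundle.

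Over $\tilde C$, the bundle $Q$ and the $K_L$-bundle induced by $Q'$ have the same central curvature, so they are isomorphic as bundles with connection. Hence $X\times_CC'$ and $X'$ are quotients of $\tilde X$ by two actions of $\pi_1(C')$. These actions differ by parallel gauge transformations of $Q$ over $\tilde C$. Such transformations form a connected group $\hat K\cong K_L$, which is normalised by $\pi_1(C)$. By Proposition \ref{prop:YM}(ii), $\hat K$ preserves $\omega$.

On $X$ write $\omega=\omega_A+c\,\omega_C+\ddb\varphi$, using any $K$-invariant metric in $\alpha$. The form $\omega_A$ is also $\hat K$-invariant, so after averaging we may assume that $\varphi$ is $\hat K$-invariant. Then $\omega$, $\omega_A$ and $\varphi$ all descend to $X'$. Thus $X'$ has an extremal metric in the class of $\omega_A+c\,\omega_C$.

A minimum point $y$ of $\mu_\tau$ is fixed by the circle, and gives a holomorphic section of $X'$ of area $2\pi\ell\,v(y)$. So $v>0$. Choose a maximal torus $\mathbb T\subset K$ whose Lie algebra contains $\tau$. Theorem \ref{thm:AJL} provides a $\mathbb T$-invariant $\omega_Y\in\alpha$ for which $\omega'=\omega_A+c\,\omega_C$ is extremal on $X'$. The computation in Proposition \ref{prop:induced} is local on the base, so $h$ is a Killing potential for $\omega_Y$.

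It remains to arrange $K_\tau$-invariance. By \eqref{eq:cent}, the centraliser of $\exp(\RR\tau)$ in $\Autr(X')$ is connected. Its Lie algebra consists of the sections of the trivial bundle with fibre $\fh^\tau$. So it is $Z_H(\tau)$, acting on the fibres. By Theorem \ref{thm:classical}(i) and \eqref{eq:cent}, the metric $\omega'$, and hence $\omega_Y$, is invariant under a maximal compact subgroup of $Z_H(\tau)$. This subgroup is conjugate to $K_\tau$ in $Z_H(\tau)$. Pulling back by an element of $Z_H(\tau)$ preserves the condition on $h$, so we obtain a $(\tau,c)$-extremal metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HK}]
(i) Necessity is Theorem \ref{thm:main}(i). For sufficiency we find a $(\tau,c)$-extremal metric for $c\gg0$, by the argument of LeBrun and Simanca \cite{LS}. By Theorem \ref{thm:classical}(i) there is a $K$-invariant extremal metric $\omega_Y$. Put $\varepsilon=1/c$ and consider
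$$S+\varepsilon\,\frac{s+2\Delta\mu_\tau}{1+\varepsilon\mu_\tau}-\mu_\zeta-a=0,$$
where all terms are computed for $\omega_Y+\ddb\varphi$. The unknowns are a $K_\tau$-invariant function $\varphi$, an element $\zeta\in\fz(\fk_\tau)$ and $a\in\RR$. For $\varepsilon=0$ there is a solution with $\varphi=0$, where the linearisation is $-\cL\dot\varphi-\mu_{\dot\zeta}-\dot a$. On invariant functions $\cL$ is real, elliptic and self-adjoint, and its kernel consists of the functions $\mu_{\dot\zeta}+\dot a$. So the linearisation is surjective between the invariant H\"older spaces. The implicit function theorem and elliptic regularity give smooth solutions for small $\varepsilon$.

(ii) Take a $K$-invariant cscK metric $\omega_Y\in\alpha$. If $A$ is flat, then $\omega_A+c\,\omega_C$ is locally a product of cscK metrics, and by uniqueness so is every cscK metric in its class.

Conversely, suppose that the class contains a cscK metric. By Theorem \ref{thm:main} there is a Yang--Mills connection $A$, and $v>0$. So $\omega_A+c\,\omega_C$ is K\"ahler, and its average scalar curvature is $\bar S=S(\omega_Y)+s/c$. The Futaki invariant of the vector field $\tau$ must vanish, so
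$$0=\int_Y(h-\bar S)\,\mu_\tau\,v\,\omega_Y^m=2\int_Y|d\mu_\tau|^2\omega_Y^m-\frac sc\int_Y\mu_\tau^2\,\omega_Y^m.$$
Since $s\leq0$, this forces $\tau=0$. Thus $A$ is flat.
\end{proof}

\subsection{Unstable bundles}

To conclude we prove Theorem \ref{thm:AB}. The main point is that the inequality $\lambda\geq0$ of Proposition \ref{prop:key} places the extremal vector field of the graded bundle in the closed chamber of the reduction $P_R$.

\begin{proof}[Proof of Theorem \ref{thm:AB}]
Let $P_R$ and $P_M$ be as in Theorem \ref{thm:HN}, and put $X_0=P_M\times_MY$. Since $K_M\subset K_\tau$, Proposition \ref{prop:induced} gives an extremal metric $\omega_0$ on $X_0$. For $\eta\in\fz(\fk_M)$, let $h_\eta$ be its mean zero Hamiltonian on $(X_0,\omega_0)$, and let $\Phi^\eta_t\in Z(M)$ be the gradient flow of $h_\eta$. Then $S(\omega_0)-\bar S=h_\zeta$ for some $\zeta\in\fz(\fk_M)$. The right-hand side of the formula to be proved is $\|h_\zeta\|^2$, where norms and inner products are in $L^2$.

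Each bundle $P_M\times_M\fn_\gamma$ has constant central curvature and non-negative degree. It lies in a single eigenbundle $\cH_{\lambda_\gamma}$ of $X_0$, and $\lambda_\gamma\geq0$ by Proposition \ref{prop:key}. Conjugation by $\Phi_t^\zeta$, which is the pushforward of vector fields, acts on $\fn_\gamma$ as $e^{-\lambda_\gamma t}$. Since $R$ is parabolic, the elements $\eta$ for which conjugation by $\Phi^\eta_t$ contracts $\fn$ as $t\to\infty$ form a non-empty open convex cone. We have just shown that $\zeta$ lies in its closure.

Fix a rational $\eta$ in this cone. After scaling $\eta$, there is a cocharacter $\rho:\CC^*\to Z(M)$ with $\rho(e^{-t})=\Phi^\eta_t$. Conjugating the transition functions of $P_R$ by $\rho(w)$ gives a holomorphic $R$-bundle over $C\times\CC$, which at $w=0$ is induced from $P_M$. Its associated $Y$-bundle is a smooth family $\cX\to\CC$ with fibres $X_w$, where $X_1=X$. In local trivialisations, $\CC^*$ acts on $\cX$ by
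$$u\cdot(b,w,y)=(b,uw,\rho(u)y).$$

Take a coupling form on $\cX$ and add $c\,\omega_C$. By adding $\ddb$ of a function and averaging over the circle, we obtain an invariant closed real $(1,1)$-form $\hat\omega$ which restricts to $\omega_0$ on $X_0$. It is K\"ahler on $X_w$ for small $|w|$. Let $\omega_t$ be the pullback of $\hat\omega$ under $e^{-t}:X\to X_{e^{-t}}$. For $t\gg0$ this is a K\"ahler metric in $\Omega$, and $\|S(\omega_t)-\bar S\|\to\|h_\zeta\|$. So $\Omega$ is K\"ahler, and the infimum is at most $\|h_\zeta\|^2$.

The contraction of $\hat\omega$ with the generator of the circle is closed. It is exact on $X_0$, onto which $\cX$ retracts, so it is exact. Thus $h_\eta$ extends to a Hamiltonian $\hat h$ for $\hat\omega$, and the metrics $\omega_t$ have potentials $\varphi_t$ with $\dot\varphi_t=2\,\hat h\circ e^{-t}$. As $t\to\infty$,
$$\|\dot\varphi_t\|\to2\|h_\eta\|,\qquad\frac{d}{dt}\cM(\varphi_t)\to-2\langle h_\eta,h_\zeta\rangle.$$
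Let $\omega\in\Omega$ be any K\"ahler metric. Apply Theorem \ref{thm:classical}(iii) to its potential and $\varphi_t$, divide by $t$, and let $t\to\infty$. This gives
$$\|S(\omega)-\bar S\|\,\|h_\eta\|\geq\langle h_\eta,h_\zeta\rangle.$$
The inequality is homogeneous and continuous in $\eta$, so it also holds for $\eta=\zeta$. Hence $\|S(\omega)-\bar S\|\geq\|h_\zeta\|$, which proves the formula.

A minimiser is extremal, so if the infimum is attained then $P$ admits a Yang--Mills connection by Theorem \ref{thm:main}. Conversely, if $A$ is such a connection, then $\omega_A+c\,\omega_C$ attains the infimum by Proposition \ref{prop:induced}.
\end{proof}

\end{document}
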